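\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cS}{\mathcal S}
\newcommand{\sC}{\mathscr C}
\newcommand{\sH}{\mathscr H}
\newcommand{\sD}{\mathscr D}
\newcommand{\disc}{{\operatorname{disc}}}
\newcommand{\inv}{{\operatorname{inv}}}
\newcommand{\hgt}{\operatorname{ht}}
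\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\numberwithin{equation}{section}
\setcounter{tocdepth}{1}
\title[A Paley--Wiener theorem without factorizability]{A Paley--Wiener theorem for all spherical varieties of split $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a homogeneous spherical variety of a split reductive $p$-adic group. We characterize its Harish-Chandra Schwartz space in terms of scattering operators and the discrete spectra of its boundary degenerations, without assuming that $X$ is wavefront, factorizable or generically injective. Along the way we prove finiteness of multiplicities, the existence of asymptotics, and a spectral gap. For wavefront $X$ the scattering operators are indexed by the little Weyl group, and the theorem takes the form obtained by Delorme, Harinck and Sakellaridis in the strongly factorizable case.
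\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is a spectral description of the Harish-Chandra Schwartz space of an arbitrary homogeneous spherical variety of a split $p$-adic group. Delorme, Harinck and Sakellaridis \cite[Theorems 1.3, 1.4]{DHS} gave such a description under four hypotheses: the variety is wavefront, it is strongly factorizable, it satisfies a generic injectivity condition, and an explicit Plancherel formula holds for it. Together these allow little more than symmetric spaces. We show that their isomorphism holds under the first hypothesis alone, and that it holds under none once the set indexing the scattering operators is enlarged. The underlying $L^2$-theory was not available in this generality, so we develop it as well.

Let $G$ be split reductive over a finite extension $F$ of $\mathbb Q_p$, with Weyl group $W$ acting on the Euclidean space $\fa$. Let $X$ be a homogeneous spherical $G$-variety, normalized as in \cite{SV,DHS} (see \S\ref{ss:conv}). It has a weight space $\fa_X\subset\fa$, spherical roots $\Delta_X$ and a little Weyl group $W_X$. For $\Theta\subset\Delta_X$ let $\fa_\Theta$ be the orthogonal complement of $\Theta$ in $\fa_X$, and $\fa_\Theta^+$ the corresponding closed face of the dominant chamber of $W_X$. A lattice $\Lambda_\Theta\subset\fa_\Theta$ acts on the boundary degeneration $X_\Theta$, commuting with $G$.

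\subsection{Asymptotics}
Finiteness of multiplicities is known for wavefront varieties \cite[Theorem 5.1.5]{SV} and for symmetric ones, and is conjectured in general, cf.\ \cite[\S3.2]{YD}. For split groups we prove the following.

\begin{theorem}[cf.\ Theorem \ref{fg} and Proposition \ref{asymp}]
For every compact open subgroup $J$, the space $\cS(X)^J$ of compactly supported $J$-invariant functions is finitely generated over the Hecke algebra $\mathcal H(G,J)$. In particular, multiplicities are finite. The equivariant exponential maps $e_\Theta:\cS(X_\Theta)\to\cS(X)$ exist for all $\Theta$.
\end{theorem}

\subsection{Paley--Wiener for the Harish-Chandra Schwartz space}
The scattering theorem of Sakellaridis and Venkatesh \cite[Theorem 7.3.1]{SV} requires the wavefront condition, generic injectivity, and a spectral gap which follows from their Discrete Series Conjecture; see the survey \cite[\S3.8]{BP}. Symmetric spaces are treated in \cite{De}, and real analogs in \cite{DKKS,De2}. We prove the gap for every $X$ and construct the Bernstein maps $\iota_\Theta$. Write $\iota^*_{\Theta,\disc}$ for the adjoint of $\iota_\Theta$ followed by projection to the discrete-modulo-center part $L^2(X_\Theta)_\disc$.

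Let $W(\Omega,\Theta)$ be the set of isometries of $\fa_\Theta$ onto $\fa_\Omega$ induced by $W$. It contains $W_X(\Omega,\Theta)=\{w\in W_X: w\Theta=\Omega\}$, and \emph{generic injectivity} says that the two sets are always equal. We will see that
\begin{equation}\label{Sdec}
\iota_{\Omega,\disc}^*\,\iota_\Theta|_{L^2(X_\Theta)_\disc}=\sum_{w\in W(\Omega,\Theta)}S_w
\end{equation}
for unique bounded $G$-morphisms $S_w:L^2(X_\Theta)_\disc\to L^2(X_\Omega)_\disc$, each $w$-equivariant for a subgroup of finite index in $\Lambda_\Theta$. Call a collection $(f_\Theta)_\Theta$ \emph{invariant} if
\begin{equation}\label{invrel}
f_\Theta=\sum_{\Omega}\ \sum_{w\in W(\Theta,\Omega):\ u\in w\fa_\Omega^+}S_wf_\Omega
\end{equation}
for every $\Theta$ and every $u\in\fa_\Theta$ not on the boundary of any of the cones $w\fa_\Omega^+$. Let $\theta_\Theta$ be the proportion of the unit ball of $\fa_\Theta$ which lies in $\fa_\Theta^+$. Let $\sC(X)$ be the Harish-Chandra Schwartz space, and $\sC(X_\Theta)_\disc=\sC(X_\Theta)\cap L^2(X_\Theta)_\disc$.

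\begin{theorem}[cf.\ Theorems \ref{L2thm} and \ref{PW}]\label{main}
For every $X$, the map $\iota^*=(\iota_{\Theta,\disc}^*)_\Theta$ identifies $L^2(X)$ with the invariant collections in $\bigoplus_\Theta L^2(X_\Theta)_\disc$, and $\|f\|^2=\sum_\Theta\theta_\Theta\|\iota_{\Theta,\disc}^*f\|^2$. The operators $S_w$ act continuously on discrete Harish-Chandra Schwartz spaces, and $\iota^*$ restricts to an isomorphism of topological $G$-modules
\[
\sC(X)\xrightarrow{\ \sim\ }\Bigl(\bigoplus_\Theta\sC(X_\Theta)_\disc\Bigr)^\inv ,
\]
with inverse $(f_\Theta)_\Theta\mapsto\sum_\Theta\theta_\Theta\,\iota_\Theta f_\Theta$.
\end{theorem}

\begin{theorem}[cf.\ \S\ref{sec:wf}]\label{mainwf}
Assume that $X$ is wavefront or generically injective. Then $S_w=0$ for $w\notin W_X(\Omega,\Theta)$. The remaining $S_w$ are unitary, they satisfy $S_wS_{w'}=S_{ww'}$, and a collection is invariant if and only if $S_wf_\Theta=f_\Omega$ for all $w\in W_X(\Omega,\Theta)$.
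\end{theorem}

Without factorizability the discrete spectrum cannot be moved by twisting with characters. It nevertheless forms a smooth bundle, which makes Theorem \ref{main} explicit.

\begin{theorem}[cf.\ \S\ref{ss:bundle}]\label{mainbundle}
As $\chi$ runs over all unitary characters of $\Lambda_\Theta$, the discrete parts of the spaces $L^2(\Lambda_\Theta\backslash X_\Theta,\chi)^J$ form a smooth vector bundle $\mathscr L_\Theta^J$ of finite rank. Fourier transform along $\Lambda_\Theta$ identifies $\sC(X_\Theta)_\disc^J$ with its smooth sections. Hence
\[
\sC(X)^J\simeq\Bigl(\bigoplus_\Theta C^\infty(\widehat{\Lambda_\Theta},\mathscr L^J_\Theta)\Bigr)^\inv.
\]
\end{theorem}

One question is left open. When $X$ is neither wavefront nor generically injective, for instance $\mathrm{GL}_2\backslash\mathrm{SO}_5$, we do not prove that $S_w=0$ for $w\notin W_X(\Omega,\Theta)$, which is what the conjectures of \cite{SV} lead one to expect. Theorem \ref{main} does not depend on the answer. We also do not treat non-split groups, Whittaker induction, or the second theorem of \cite{DHS}, on $\cS(X)$.

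\subsection{Proofs}
There are two main steps. Proposition \ref{unfold} is an obstruction to the distinction of cuspidal representations by an arbitrary algebraic subgroup. Its proof borrows the deformation of Whittaker pairs from Gomez, Gourevitch and Sahi \cite{GGS}, and applies it to an extremal cocharacter. Finite generation follows; the link between that property and finite multiplicities goes back to \cite{AAG}, and its use for asymptotics to \cite{SV,BK}.

Proposition \ref{key} says that a morphism from $\cS(X)$ to an irreducible representation cannot decay in a direction in which the supercuspidal support is generic. It uses a $p$-adic form of the volume computation of Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS}, whose error term is given a sign by Proposition \ref{unfold}. From it we deduce the spectral gap, the completeness of wave packets, and the fact that all denominators are products of binomials.

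The averaging argument for $\iota_\Theta$ is Bernstein's, as presented in \cite{SV}. The idea of tiling by cones is also from \cite{SV}, and that of removing linear poles by square integrability is from \cite{DHS}. Theorem \ref{mainwf} is obtained by passing to a torus bundle over $X$, for which generic injectivity is proved in Appendix \ref{app}.

\part{Structure and finiteness}

\section{Boundary degenerations and the Bernstein center}

\subsection{Conventions}\label{ss:conv}
Let $\varpi$ be a uniformizer of $F$ and $q$ the order of the residue field. Varieties and their $F$-points are denoted by the same letter. Fix a split maximal torus and a Borel subgroup $A\subset B$. Fix a nondegenerate invariant form on $\fg$, rational and positive definite on $\fa=X_*(A)\otimes\RR$; it identifies $\fg$ and $\fa$ with their duals.

As in \cite{SV,DHS}, $X$ is quasi-affine and carries a positive eigenmeasure, actions on functions are normalized to be unitary, and the connected center of $G$ surjects onto $\mathcal Z(X)=\operatorname{Aut}_G(X)^0$. The last condition is a normalization, achieved by enlarging $G$. The results of Sections \ref{sec:fg}--\ref{sec:PW} do not depend on it, and \emph{they will also be applied with any $X_\Xi$ in place of $X$}.

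Let $\Lambda\subset\fa_X$ be the lattice dual to the weights of $X$. Put $\Lambda_\Theta=\Lambda\cap\fa_\Theta$, $\Lambda_\Theta^+=\Lambda\cap\fa^+_\Theta$ and $\Lambda^+=\Lambda_\emptyset^+$. For $b\in\Lambda^+$ let $\Theta(b)$ be the set of spherical roots orthogonal to $b$. We write $\delta_x$ for the characteristic function of $xJ$ divided by its $L^2$-norm.

\subsection{Geometry at infinity}
We use the following consequences of the local structure theorem; see \cite[\S\S2.3--2.5, 4.1--4.3]{SV} and \cite[\S\S2.3, 2.6]{DHS}. They do not involve the wavefront condition.

(G1) The variety $X_\Theta$ is quasi-affine and spherical, with weight space $\fa_X$ and spherical roots $\Theta$, and $(X_\Theta)_\Omega=X_\Omega$. The torus $\mathcal Z(X_\Theta)$ has cocharacter lattice $\Lambda_\Theta$; it acts on a $B$-eigenfunction through its weight. We let $b\in\Lambda_\Theta$ act on points by $b\cdot x=b(\varpi^{-1})x$, and on functions by the unitary operator $T_b\delta_x=\delta_{b\cdot x}$.

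(G2) Define $\hgt:X_\Theta/J\to\fa_X$ by $(\nu,\hgt x)=\log_q\max_{k\in K}|f_\nu(xk)|$. Here $K\supset J$ is compact open, and the $f_\nu$ are regular $B$-eigenfunctions whose weights form a basis of $\fa_X$. The number of $J$-orbits with height in a unit ball is uniformly bounded, and $(\gamma,\hgt x)$ is bounded below for $\gamma\in\Theta$. Moreover $\hgt(b\cdot x)=\hgt x+b$, and $\hgt(xg)-\hgt x$ is bounded for $g$ in a compact set. The space $\sC(X_\Theta)^J$ is defined by the norms $\|f\|_n=\|(1+|\hgt|)^nf\|$.

(G3) Let $N_\Theta(r)$ be the subset, of $X_\Theta$ or of $X$, where $(\gamma,\hgt x)\ge r$ for all $\gamma\in\Delta_X\smallsetminus\Theta$. For large $r$ there is a measure-preserving identification $\exp$ between $J$-orbits in neighborhoods of this shape in $X_\Theta$ and in $X$, which changes heights by a bounded amount. It commutes with $\mathcal Z(X)$, is transitive in $\Theta$, and commutes with any given element of $\mathcal H(G,J)$ once $r$ is large enough.

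(G4) Let $y\in X$ and let $\lambda$ be a cocharacter of $G$. There are $b\in\Lambda^+$ and $y_0\in X_{\Theta(b)}$ such that $y\lambda(\varpi^{-n})J=\exp((nb)\cdot y_0J)$ for each $J$ and all large $n$. If $b\in\Lambda_{\Delta_X}$, then $y_0=\lim_{t\to\infty}b(t)^{-1}y\lambda(t)$.

To see (G4), extend the arc to a smooth toroidal compactification. Its orders of contact with the boundary give $b$, and its leading coefficients give a point $y_0$ of the normal bundle. Near the limit point, $J$-orbits contain boxes of fixed size in logarithmic coordinates, so the two arcs eventually lie in corresponding orbits.

\subsection{The Bernstein center}
We use the results of \cite{Be,Re}. We take $J$ in the usual basis of subgroups for which $\mathcal H(G,J)$-modules are equivalent to a finite sum of Bernstein blocks. The algebra $\mathcal H(G,J)$ is finite over its finitely generated center $\fz$. Call a smooth representation \emph{locally finitely generated} if its $J$-invariants are finite over $\fz$ for all $J$. This property is stable under subquotients, extensions and parabolic induction.

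A smooth representation is \emph{cuspidal} if its proper Jacquet modules vanish. Every smooth $\mathcal V$ has a largest cuspidal direct summand, and embeds as
\begin{equation}\label{embed}
\mathcal V\hookrightarrow\bigoplus_{P\supset A} I_P\bigl((\mathcal V_P)_{\mathrm{cusp}}\bigr),
\end{equation}
where $I_P$ and $\mathcal V_P$ denote normalized induction and Jacquet module.

Let $\mathcal T$ be the variety of pairs $(M,\sigma)$ belonging to our blocks, with $M\supset A$ a Levi subgroup and $\sigma$ irreducible cuspidal. Then $\Spec\fz=\mathcal T/W$, and we write $[\sigma]$ for the class of $\sigma$. For a central cocharacter $\beta$ of $M$, let $\omega_\sigma(\beta)$ be the scalar $\sigma(\beta(\varpi))$. These cocharacters span a subspace $\fa_M\subset\fa$, and $|\omega_\sigma|$ is given by an element $\operatorname{Re}\sigma\in\fa_M$. A \emph{coset} of direction $V$, for a rational subspace $V\subset\fa_M$, is an orbit in $\mathcal T$ of the unramified characters with logarithm in $V\otimes\CC$.

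\section{Unfolding cuspidal representations}

An element of $\fg^*$ is called nilpotent if it vanishes on a Borel subalgebra over $\bar F$.

\begin{proposition}\label{unfold}
Let $R\subset G$ be an $F$-subgroup, and $\chi:R\to\Gm$ an $F$-character trivial on $(R\cap Z(G))^0$. Suppose that a cuspidal representation $\pi$ has a nonzero linear form which transforms under $(\ker\chi)(F)$ by a positive character. Then $d\chi$ is the restriction of a nilpotent element of $\fg^*$.
\end{proposition}

\begin{proof}
Fix a nontrivial character $\mathbf e$ of $F$. Consider triples $(R,\psi,\chi)$, with $R$ a connected $F$-subgroup and $\psi:R\to\Ga$, $\chi:R\to\Gm$ homomorphisms over $F$. Call such a triple \emph{bad} if:
\begin{enumerate}
\item[(a)] $\chi$ is trivial on $(R\cap Z(G))^0$;
\item[(b)] $d\psi+d\chi$ is not the restriction of a nilpotent element;
\item[(c)] $\pi$ has a nonzero form transforming under $(\ker\chi)(F)$ by $\mathbf e\circ\psi$ times a positive character.
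\end{enumerate}
If the proposition fails, $(R^0,0,\chi)$ is bad. We show that bad triples do not exist.

In a bad triple $\chi\ne1$. Indeed, by the Borel--Tits theorem there is a parabolic $LU$ such that $U$ contains the unipotent radical of $R$ and $L$ contains a Levi subgroup of $R$. Extend $d\psi$ arbitrarily to the Lie algebra of $U$, and by zero on that of the opposite parabolic. This extension is nilpotent.

\emph{Step 1: an extremal grading.} An element $S\in\fa$ orthogonal to the center, or a $G(F)$-conjugate of one, grades $\fg=\bigoplus\fg_i$. It defines a parabolic $P_S$ with Levi subgroup $L_S$, and normal subgroups $U_{>2}\subset U_{\ge2}$. Say that $S$ is \emph{adapted} to a triple if $U_{>2}\subset\ker\psi\subset R\subset P_S$.

Consider the dominant $S$ which are adapted to some bad triple. This set contains $0$. It is a union of closed faces of the decomposition of $\fa$ by the hyperplanes $\alpha=0$ and $\alpha=2$, where $\alpha$ runs over the roots. It is bounded: if $\alpha(S)>2$ for a simple root, then $U_{>2}$ contains the unipotent radical of a proper parabolic, and (c) contradicts cuspidality. Choose $S$ of maximal norm in this set. It is a vertex, hence rational. Let $(R,\psi,\chi)$ be a bad triple to which it is adapted.

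\emph{Step 2: Fourier expansion along $N=U_{\ge2}$.} The $U_{>2}$-coinvariants of $\pi$ form a smooth representation of the vector group $N/U_{>2}=\fg_2$. They are therefore the compactly supported sections of a sheaf on $\fg_2^*$, whose stalks are the twisted Jacquet modules $\pi_{N,\mathbf e\circ\varphi}$. The form in (c) is an equivariant distribution on this sheaf. By \cite[Theorems 6.9, 6.15]{BZ}, some orbit carries a nonzero distribution with the same equivariance. By Frobenius reciprocity, there are $\varphi\in\fg_2^*$ and a nonzero form on $\pi_{N,\mathbf e\circ\varphi}$ which transforms under the stabilizer of $\varphi$ in $\ker\chi$ by $\mathbf e\circ\psi$ times a positive character. In particular $\varphi=\psi$ on $R\cap N$.

Put $R'=R_\varphi^0N$. Extend $\psi$ to $R'$ by $\varphi$, and $\chi$ trivially. The new triple satisfies (c). It satisfies (a) because a maximal torus of $R'$ lies in $R$.

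To check (b), suppose that a nilpotent $\eta$ restricts to $d\psi+d\chi$ on $\operatorname{Lie}R'$. Conjugating $\eta$ by $\exp v\in N$ changes its restriction to $\operatorname{Lie}R$ by the form $\varphi([v,\cdot\,])$. These forms exhaust the annihilator of $\operatorname{Lie}R_\varphi$. So a conjugate of $\eta$ restricts to $d\psi+d\chi$ on $\operatorname{Lie}R$, which is excluded.

Replacing $R$ by $R'$, we may assume that $R\supset N$ and $\psi|_N=\varphi$. The image $\bar R$ of $R$ in $L_S$ then fixes $\varphi$.

\emph{Step 3: increasing the norm.} Suppose that $z\neq0$ is a rational $F$-cocharacter of $L_S$, orthogonal to the center of $G$, such that
\[
z\text{ fixes }\varphi,\qquad \bar R\subset P_z,\qquad (S,z)\ge0.
\]
For small $\epsilon>0$, the group $P_{S+\epsilon z}$ contains $R$. The part of $\fg$ on which $S+\epsilon z$ has weight $>2$ is the sum of $\fg_{>2}$ and of the part of $\fg_2$ of positive $z$-weight, and $\psi$ vanishes on both. Thus $S+\epsilon z$ is adapted and longer than $S$, a contradiction. It remains to find $z$.

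Represent $\varphi$ by $f\in\fg_{-2}$, and complete it to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fg_0$ and $e\in\fg_2$; take $h=0$ if $f=0$. Any cocharacter centralizing the triple is orthogonal to $h$.

If $S\ne h$, take $z=S-h$. It centralizes the triple, and $(S,z)=(z,z)$. The centralizer of $f$ lies in $P_{-h}$, and $P_{-h}\cap L_S=P_z\cap L_S$, so $\bar R\subset P_z$.

If $S=h$, then $\bar R$ lies in the connected centralizer $C$ of the triple, which is reductive. If $\bar R$ is not reductive, it lies in a proper $F$-parabolic of $C$, by Borel--Tits; take for $z$ a cocharacter of the derived group of $C$ defining that parabolic. If $\bar R$ is reductive, it has a central $F$-cocharacter on which $\chi$ is nontrivial. By (a) this cocharacter is not central in $G$, and we take for $z$ its projection orthogonal to the center.
\end{proof}

\begin{corollary}\label{cuspcor}
Let $H\subset G$ be spherical and $\omega$ a positive character of $H$. Assume that the compactly induced representation $\ind_H^G\omega$ has nonzero cuspidal part. Then:
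\begin{enumerate}
\item $Z(G)^0$ surjects onto $\mathcal Z(H\backslash G)$;
\item if $\lambda$ is a central cocharacter of $G$ orthogonal to $\fh\cap\operatorname{Lie}Z(G)$, then $\lambda+n\in\fh^\perp$ for some nilpotent $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Evaluation at $1$ is a nonzero $(H,\omega)$-equivariant form on the cuspidal part. For (2), apply the proposition to the restriction to $H$ of a character of $G$ proportional to $\lambda$.

If (1) fails, choose a subgroup $\Gm$ of the split torus $\mathcal Z(H\backslash G)$ outside the image of $Z(G)^0$. Let $R$ be its preimage in the normalizer of $H$, and $\chi:R\to\Gm$ the projection. The proposition extends $d\chi$ to a form $\eta$ vanishing on $\fh$ and on a Borel subalgebra $\mathfrak b'$. The corresponding Borel subgroup has finitely many orbits on $H\backslash G$, so $\Gm$ preserves each of them. Hence $\operatorname{Lie}R\subset\fh+\mathfrak b'$, and $d\chi=0$, which is absurd.
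\end{proof}

\section{Finite generation and smooth asymptotics}\label{sec:fg}

Let $P=MN$ be a parabolic. It has finitely many orbits on the $F$-points of a homogeneous spherical variety. They give a filtration of the Jacquet module of $\ind_H^G\omega$, or of $\cS(X)$, in which the orbit $yP$ contributes $\ind_{M_y}^M\omega_y$. Here $M_y$ is the image in $M$ of the stabilizer of $y$ in $P$, a spherical subgroup, and $\omega_y$ is a positive character. Call the orbit \emph{cuspidal} if this contribution has nonzero cuspidal part.

\begin{theorem}\label{fg}
For every spherical $H\subset G$ and every positive character $\omega$, the representation $\ind_H^G\omega$ is locally finitely generated.
\end{theorem}

\begin{proof}
By \eqref{embed} and the filtration, it is enough to treat the cuspidal part, for all split groups. We may assume $H$ connected. Let $\phi:H\to T$ be its maximal split torus quotient, and let $X'$ be the quotient of $G\times T$ by the graph of $\phi$. Rational characters and positive characters of the graph extend to $G\times T$. Hence $X'$ is a quasi-affine spherical variety with an eigenmeasure, and $\ind_H^G\omega$ is, up to a twist, a quotient of $\cS(X')$ on which $T$ acts by a character. So it suffices to treat the cuspidal part of $\cS(X)$, for $X$ quasi-affine with an eigenmeasure.

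By Corollary \ref{cuspcor}(1) we may assume that $Z(G)^0$ surjects onto $\mathcal Z(X)$. By the same corollary, the idempotent $\varepsilon\in\fz$ of the cuspidal blocks kills $\cS(X_\Theta)^J$ for all $\Theta\ne\Delta_X$. By (G3), it kills $\delta_x$ for $x\in N_\Theta(r)$ and $r$ large. The remaining $J$-orbits are finite in number modulo $Z(G)$.
\end{proof}

Write $\cS_\Theta=\cS(X_\Theta)^J$ and $\cS=\cS(X)^J$.

\begin{proposition}\label{asymp}
There is a unique $G$-morphism $e_\Theta:\cS(X_\Theta)\to\cS(X)$ which, for each $J$, agrees with $\exp$ on some $N_\Theta(r)$. If $e_\Omega^\Theta$ denotes the analogous map for $X_\Theta$, then $e_\Theta e_\Omega^\Theta=e_\Omega$.
\end{proposition}

\begin{proof}
Take a finite presentation of $\cS_\Theta$ over $\mathcal H(G,J)$, with generators $m_i$. For finitely many generators $b'$ of the monoid $\Lambda_\Theta^+$, write $T_{b'}m_i=\sum_j h_{b'ij}m_j$. For every $b$, the elements $T_bm_i$ are again generators, with the same relations.

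Fix $b$ deep in $\Lambda_\Theta^+$. By (G3), there is a module map $e_\Theta$ with $e_\Theta T_bm_i=\exp T_bm_i$. Using the $h_{b'ij}$ inductively, the same equality holds with $b$ replaced by any element of $b+\Lambda_\Theta^+$. Hence, for every $m\in\cS_\Theta$, we have $e_\Theta T_cm=\exp T_cm$ for all $c$ deep enough in $\Lambda^+_\Theta$. This property determines $e_\Theta$, so these maps are compatible as $J$ varies and commute with $\Lambda_{\Delta_X}$.

For transitivity, translate generators of $\cS_\Omega$ first by a deep element of $\Lambda_\Omega^+$, and then by a much deeper element of $\Lambda_\Theta^+$. On the resulting generators both sides equal $\exp$.

Finally, by transitivity and induction on $|\Theta|$, we have $e_\Theta=\exp$ on $N_\Omega(r)$ for all $\Omega\subsetneq\Theta$ and large $r$. The rest of $N_\Theta(r)$ meets finitely many $\Lambda_\Theta$-orbits in $X_\Theta/J$, and on each of them $e_\Theta=\exp$ far enough out.
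\end{proof}

\begin{lemma}\label{poly}
For $b\in\Lambda_\Theta$ there are a monic $p_b\in\fz[x]$ with $p_b(T_b)=0$ on $\cS_\Theta$, and an integer $n\geq1$, with the following property. Every root $\rho$ of $p_b$ at a point $[\sigma]$ satisfies $\rho^n=c\,\omega_\sigma(\beta)$, where $c>0$ and the central cocharacter $\beta$ of $M$ range over a fixed finite set.
\end{lemma}

\begin{proof}
The torus $\mathcal Z(X_\Theta)$ preserves each geometric $P$-orbit and acts on $M_y\backslash M$. By Corollary \ref{cuspcor}(1), for suitable $n$, the operator $T_b^n$ preserves each $P$-orbit, and acts on the contribution of a cuspidal one as $c\,\beta(\varpi)$, with $c>0$ and $\beta$ central in $M$.

For each such orbit, form the polynomial $\prod_{\beta'}(x^n-c\,\omega_\sigma(\beta'))$ on $\mathcal T$, where $\beta'$ runs over the $W$-conjugates of $\beta$ central in the Levi subgroup of $\sigma$. Multiply it by factors $x^n-1$ to make its degree constant. Its coefficients lie in $\fz$. By \eqref{embed}, the product of these polynomials over all $P$ and all cuspidal orbits kills $T_b$.
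\end{proof}

\part{Exponents and scattering}

\section{Leading exponents}

\subsection{An arrangement of cosets}
For a cuspidal $P$-orbit $yP$ on some $X_\Theta$, consider those $\sigma$ whose central character agrees with $\omega_y$ on the cocharacters of $Z(M)\cap M_y$. They form a finite union of cosets, whose direction is the orthogonal complement of these cocharacters in $\fa_M$.

If $M$ is a maximal Levi subgroup of a Levi subgroup $M'$, consider those $\sigma$ whose induction to $M'$ is reducible. By generic irreducibility \cite[VI.8]{Re}, they form a finite union of cosets of direction $\fa_{M'}$.

Fix a finite $W$-stable family $\mathscr A$ of cosets which contains all of the above and the components of $\mathcal T$, and is closed under taking components of intersections. Let $V_\sigma$ be the direction of the smallest member containing $\sigma$, and $\Lambda_\sigma=V_\sigma\cap X_*(A)$.

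For $s\in\Spec\fz$, let $\cS_{\Theta,s}$ be the fiber of $\cS_\Theta$, a finite-dimensional space. Let $\cS_{\Theta,s}[T_b=\rho]$ denote a generalized eigenspace.

\begin{proposition}\label{key}
For each $\lambda\in X_*(A)$ there is a finite set $\mathcal B_\lambda\subset\Lambda^+\times\Z_{\ge0}$ such that, whenever $\lambda\in\Lambda_\sigma$ and $s=[\sigma]$,
\[
\cS_s=\sum_{(b,k)\in\mathcal B_\lambda}e_{\Theta(b)}\,\cS_{\Theta(b),s}\bigl[T_b=q^{k/2}\omega_\sigma(\lambda)\bigr].
\]
Moreover, if $(b,0)\in\mathcal B_\lambda$ and $b\in\Lambda_{\Delta_X}$, then $b\in W\lambda$.
\end{proposition}

\begin{proof}
It suffices to show that a nonzero morphism $\cS(X)\to\pi$, with $\pi$ irreducible of supercuspidal support $s$, is nonzero on one of the summands. Let $\fg=\bigoplus\fg_i$ be the grading by $\lambda$, and $Q=LU$ the corresponding parabolic.

\emph{Step 1: an orbit.} There is an embedding $\pi\hookrightarrow I_{P_0}(\sigma)$ for some parabolic $P_0$ with Levi subgroup $M$. Put $P=(P_0\cap L)U$. A minimal gallery from $P_0$ to $P$ crosses only walls $\fa_{M'}$ which do not contain $\lambda$. As $\lambda\in V_\sigma$, the induction of $\sigma$ to each such $M'$ is irreducible. Hence $I_{P_0}(\sigma)\simeq I_P(\sigma)$.

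Evaluation at $1$ now gives a nonzero $P$-equivariant distribution on $X$ with values in $\sigma$. Choose an orbit $Y=yP$ open in its support. Near $Y$ the distribution factors through restriction to $Y$, so $Y$ is cuspidal and $\sigma$ is a quotient of $\ind_{M_y}^M\omega_y$. By the definition of $V_\sigma$ and Corollary \ref{cuspcor}(2), there is a nilpotent $n\in\mathfrak m$ with $\lambda+n\in\mathfrak m_y^\perp$.

Compose with a suitable smooth form on $\sigma$, and move $y$ within $Y$. We obtain a $U$-invariant distribution $\ell$ which, near $y$, is a nonzero multiple of a positive smooth measure on $Y$. With $a=\lambda(\varpi^{-1})$ and $g_i=\dim\fg_i$, it satisfies
\begin{equation}\label{equiv}
\ell(a\cdot f)=q^{\frac12\sum_{i>0}ig_i}\,\omega_\sigma(\lambda)^{-1}\ell(f).
\end{equation}

\emph{Step 2: an inequality.} Let $H$ be the stabilizer of $y$. Let $\fh_i$ be the image of $\fh\cap\fg_{\ge i}$ in $\fg_i$, of dimension $h_i$. Put $\fh'=\bigoplus\fh_i$, a subalgebra, and $\mathfrak r=\fh'^\perp=\bigoplus\mathfrak r_i$.

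The form $\lambda+n$ on $\mathfrak p\cap\mathfrak l$ vanishes on $\fh_0\cap\mathfrak p$. Extend it to an element $\eta\in\mathfrak l$ vanishing on $\fh_0$. Then $\eta\in\mathfrak r_0$, and its semisimple part is $\lambda$. Therefore $\operatorname{ad}\eta$ maps $\fh_i$ injectively into $\mathfrak r_i$ for $i\neq0$. As $\dim\mathfrak r_i=g_i-h_{-i}$, we get
\[
k:=\sum_{i>0}i\,(g_i-h_i-h_{-i})\ge0,
\]
and $k=0$ only if $[\fh_i,\eta]=\mathfrak r_i$ for all $i\ne0$.

\emph{Step 3: volumes.} Write $u_m\approx v_m$ if $u_m/v_m$ is a nonzero constant times a positive sequence bounded away from $0$ and $\infty$. Let $J'$ be the exponential of a small graded lattice in $\fg$. Put $K_m=a^mJ'a^{-m}$ and $K_m'=K_m\cap J'$.

Since $J'\cap P\subset K_m'\subset J'$, we have $\ell(1_{yK_m'})\approx1$. Since $K_m=K_m'(K_m\cap U)$ and $\ell$ is $U$-invariant,
\[
\frac{\ell(1_{yK_m})}{\Vol(yK_m)}=\frac{\ell(1_{yK'_m})}{\Vol(yK'_m)} .
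\]
For a compact open subgroup $K$, the volume of $yK$ is proportional to $\Vol(K)/\Vol_H(H\cap K)$. For our subgroups, the denominator is the volume of the intersection of $\fh$ with the corresponding lattice. Computing in a basis of $\fh$ adapted to the filtration $\fg_{\geq i}$, we find
\[
\Vol(yK_m)\approx q^{-m\sum_{i>0}i(h_i-h_{-i})},\qquad
\Vol(yK_m')\approx q^{-m\sum_{i>0}i(g_i-h_{-i})}.
\]
The function $a^m\cdot\delta_{ya^m}$, formed with $J'$, is $1_{yK_m}/\Vol(yK_m)^{1/2}$. So \eqref{equiv} gives
\begin{equation}\label{lead}
\ell(\delta_{ya^m})\approx\rho^m,\qquad \rho=q^{k/2}\omega_\sigma(\lambda).
\end{equation}

By (G4), $\delta_{ya^m}=e_{\Theta(b)}T_b^m\delta_{y_0}$ for large $m$. By (G2), $b$ is bounded in terms of $\lambda$, and clearly so is $k$. Suppose that $\ell\circ e_{\Theta(b)}$ vanishes on the generalized $\rho$-eigenspace of $T_b$. Then the bounded sequence $\rho^{-m}\ell(\delta_{ya^m})$ satisfies a linear recurrence of which $1$ is not a root, so its Ces\`aro means tend to $0$. This contradicts \eqref{lead}, and proves the first assertion.

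\emph{Step 4: the case $k=0$, $b\in\Lambda_{\Delta_X}$.} We use Knop's theorem \cite[Satz 5.4]{Kn}: for a spherical variety $H\backslash G$, the closure of the image of $\fh^\perp$ in $\fg/\!/G=\fa/W$ is the image of the weight space. In this step we work over $\bar F$.

By (G4), the stabilizer $H'$ of $y_0\in X$ has Lie algebra $\lim\operatorname{Ad}\lambda(t)^{-1}\fh=\fh'$, and $y_0\lambda(t)=b(t)y_0$. Let $G\times\Gm$ act on $X$, the second factor through $b$. The annihilator of the stabilizer of $y_0$ is $\{(\zeta,(\zeta,\lambda)):\zeta\in\mathfrak r\}$, and the weight space is $\{(\nu,(\nu,b)):\nu\in\fa_X\}$. Since $k=0$, the set $H'\cdot\mathfrak r_0$ is dense in $\mathfrak r$.

Let $\mathfrak c\subset\fa/W_L$ be the closure of the image of $\mathfrak r_0$. It is irreducible and contains the class of $\lambda$. By Knop's theorem, the finite map $x\mapsto(Wx,(x,\lambda))$ sends $\mathfrak c$ onto the image of the weight space. An irreducible component of the preimage of $\mathfrak c$ in $\fa$ is therefore of the form $w\fa_X$, where $w$ can be chosen so that $(x,\lambda)=(x,wb)$ on it. This component contains $\lambda$, which is fixed by $W_L$. Hence $\lambda=wb$.
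\end{proof}

\section{The spectral gap and the Bernstein maps}

Put $\sH_\Theta=L^2(X_\Theta)^J$ and $\sH=L^2(X)^J$. The algebra $\fz$ acts on them by bounded normal operators. Choose one measure $\mu$ on $\Spec\fz$ dominating all the spectral measures, and write $\sH_\Theta=\int\sH_{\Theta,s}\,d\mu(s)$. For almost every $s$, the space $\sH_{\Theta,s}$ is a quotient of $\cS_{\Theta,s}$, with a unitary action of $\Lambda_\Theta$. Bounded $\fz$-linear operators act fiberwise.

\begin{proposition}\label{gap}
For almost every $s$ the following hold.
\begin{enumerate}
\item For $b\in\Lambda^+$ and $|\rho|>1$, the image of $e_{\Theta(b)}\cS_{\Theta(b),s}[T_b=\rho]$ in $\sH_s$ is zero.
\item If $\sH_s\neq0$ and $s=[\sigma]$, then $\operatorname{Re}\sigma\perp V_\sigma$.
\end{enumerate}
Consequently, the roots of each $p_b$ take finitely many absolute values on the spectrum of $\fz$ in any $\sH_\Xi$.
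\end{proposition}

\begin{proof}
For $m\in\cS_{\Theta(b)}$ we have $\|e_{\Theta(b)}T_b^nm\|=\|m\|$ for large $n$. So $\sum_n n^{-2}\|e_{\Theta(b)}T_b^nm\|_s^2$ is finite almost everywhere, which gives (1). By (1) and Proposition \ref{key}, $\sH_s\neq0$ forces $|\omega_\sigma(\lambda)|\le1$ for all $\lambda\in\Lambda_\sigma$. Applying this to $\pm\lambda$ gives (2).

On a coset of direction $V$, the condition $\operatorname{Re}\sigma\perp V$ determines $\operatorname{Re}\sigma$. So only finitely many real parts occur in the spectrum, and Lemma \ref{poly} gives the last claim.
\end{proof}

\subsection{Companion operators}\label{ss:comp}
Let $\mathscr B$ be the algebra of bounded operators on $\sH_\Xi$, or on a finite power of it, whose iterated commutators with the coordinates of $\hgt$ are bounded. Its elements act continuously on $\sC(X_\Xi)^J$. By (G2) it contains $\fz$ and $\Lambda_\Xi$. It is stable under inverses, hence under holomorphic functional calculus.

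Let $p_b$ have degree $d$, and let $C_b\in\mathscr B$ be its companion matrix, acting on $\sH_\Xi^d$. By Proposition \ref{gap}, its spectrum lies on finitely many circles centered at $0$. Let $E^-,E^0,E^+\in\mathscr B$ be the Riesz projections for absolute values $<1$, $=1$ and $>1$. We record three facts.
\begin{itemize}
\item The norm of $C_b^nE^-$ decays exponentially, and that of $C_b^nE^0$ is $O(n^{d-1})$. The second bound is seen by triangularizing the matrix $C_b(s)$.
\item By the Leibniz rule, $C_b^nE^-$ decays exponentially and $C_b^nE^0$ grows at most polynomially for each norm $\|\cdot\|_j$ as well.
\item If $C_b^nv$ is bounded for $n\geq0$, then $E^+v=0$.
\end{itemize}

\begin{proposition}\label{Bern}
Let $b\in\Lambda^+$ and $\Theta=\Theta(b)$. There is a unique bounded $\mathcal H(G,J)$-linear map $\iota_\Theta:\sH_\Theta\to\sH$ with $\|(\iota_\Theta-e_\Theta)T_b^nm\|\to0$ for all $m\in\cS_\Theta$. It depends only on $\Theta$, is compatible with changing $J$, and commutes with $\Lambda_{\Delta_X}$. Moreover:
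\begin{enumerate}
\item $\|(\iota_\Theta-e_\Theta)\delta_y\|\ll e^{-\epsilon r}$ for $y\in N_\Theta(r)$ and $r$ large, with $\epsilon>0$;
\item $\iota_\Theta\iota_\Omega^\Theta=\iota_\Omega$;
\item in almost every fiber, $\iota_\Theta$ agrees with $e_\Theta$ on $\cS_{\Theta,s}[T_b=\rho]$ for $|\rho|=1$;
\item $\iota_\Theta\cS_\Theta\subset\sC(X)$, and $(\iota_\Theta-e_\Theta)T_b^nm\to0$ in $\sC(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $v(m)=(e_\Theta T_b^im)_{0\le i<d}$, so that $v(T_bm)=C_bv(m)$. The sequence $v(T_b^nm)$ is bounded, so $E^+v(m)=0$. Define $\iota_\Theta m$ as the first entry of $E^0v(m)$. Then $(e_\Theta-\iota_\Theta)T_b^nm$ is the first entry of $C_b^nE^-v(m)$. This gives (3) and (4). It gives (1) upon writing $y=(nb)\cdot y'$, with $n\gg r$ and $y'$ still in the region where $e_\Theta=\exp$.

Suppose that $u_n=\sum_\rho\rho^nQ_\rho(n)$, with at most $d$ numbers $\rho$ of absolute value $1$ and with vector-valued polynomials $Q_\rho$. Then
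\begin{equation}\label{avg}
\|u_0\|^2\le d\cdot\liminf_n\frac1n\sum_{i<n}\|u_i\|^2 .
\end{equation}
Indeed, the limit is $\sum\|Q_\rho\|^2$ if all $Q_\rho$ are constant, and is infinite otherwise. Apply this in each fiber to $u_n=\iota_\Theta T_b^nm$. Fatou's lemma gives $\|\iota_\Theta m\|^2\le d\|m\|^2$.

Applied to the difference of two candidates, the same argument gives uniqueness. The remaining claims follow from uniqueness and (1).
\end{proof}

\begin{lemma}\label{extend}
Let $\kappa:\sH_\Theta\to\sH_\Xi$ be bounded and $\fz$-linear, with $\kappa\cS_\Theta\subset\sC(X_\Xi)$. Then $\kappa$ maps $\sC(X_\Theta)^J$ continuously to $\sC(X_\Xi)^J$. In particular, this applies to $\iota_\Theta$.
\end{lemma}

\begin{proof}
Rename $X_\Theta$ as $X$. By (G2) it suffices to bound each $\|\kappa\delta_x\|_j$ polynomially in $|\hgt x|$. By (G2) and (G3), the $\delta_x$ fall into finitely many families $e_\Omega T_b\delta_y$, $b\in\Lambda_\Omega^+$. Fix one of them and choose generators $b_i$ of $\Lambda_\Omega^+$. We may write $b=\sum n_ib_i$, with $0\le n_i\ll1+|\hgt x|$.

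Put $\phi(n)=\kappa e_\Omega T_{\sum n_ib_i}\delta_y$, and let $\Phi(n)$ be the vector with entries $\phi(n+l)$, $0\le l_i<\deg p_{b_i}$. Then $\Phi(n)=\prod_i C_{b_i}^{n_i}\Phi(0)$, with commuting companion operators. As $\phi$ is bounded in $L^2$, each projection $E^+$ kills $\Phi(0)$. Now apply \S\ref{ss:comp}.
\end{proof}

\begin{lemma}\label{orth}
Let $b,b'\in\Lambda^+$. For almost every $s$, if $v\in\sH_{\Theta(b),s}$ and $v'\in\sH_{\Theta(b'),s}$ are eigenvectors of $T_b$ and $T_{b'}$ with the same eigenvalue, then $\langle\iota_{\Theta(b)} v,\iota_{\Theta(b')} v'\rangle$ equals $\langle v,v'\rangle$ if $b=b'$, and $0$ otherwise.
\end{lemma}

\begin{proof}
Up to an error tending to $0$, the function $\iota_{\Theta(b)}T_b^nm$ is $\exp T_b^nm$, which is supported at height $nb+O(1)$. So $T_{b'}^{-n}\iota_{\Theta(b')}^*\iota_{\Theta(b)}T_b^n$ tends weakly to $1$ if $b=b'$, and to $0$ otherwise. In each fiber, the Ces\`aro means of these operators converge boundedly to the part of $\iota_{\Theta(b')}^*\iota_{\Theta(b)}$ which preserves eigenvalues.
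\end{proof}

\section{Scattering}

\subsection{The discrete part}\label{ss:disc}
Let $\sD_\Theta\subset\sH_\Theta$ be the orthogonal complement of the images of the $\iota_\Omega^\Theta$, $\Omega\subsetneq\Theta$, and let $\Pi_\Theta$ be the projection onto it. By transitivity, the spaces $\iota_\Theta\sD_\Theta$ span a dense subspace of $\sH$.

We check that $\sD_\Theta=L^2(X_\Theta)_\disc^J$. Choose representatives $\mathcal F$ for $\Lambda_\Theta\backslash X_\Theta/J$ whose heights stay near the span of $\Theta$. By Proposition \ref{Bern}(1), applied to the maximal proper subsets of $\Theta$,
\begin{equation}\label{decay}
\|\Pi_\Theta\delta_x\|\ll e^{-\epsilon|\hgt x|}\qquad(x\in\mathcal F).
\end{equation}
The sum of the squares is finite. So the fibers of $\Pi_\Theta$ over $\widehat{\Lambda_\Theta}$ have finite rank almost everywhere, and their images are sums of discrete series.

Conversely, an irreducible submodule of $L^2(\Lambda_\Theta\backslash X_\Theta,\chi)^J$ has no nonzero morphism to $L^2(\Lambda_\Theta\backslash X_\Omega,\chi)^J$ for $\Omega\subsetneq\Theta$. By Theorem \ref{fg} its image would consist of $\Lambda_\Omega$-finite functions, and these are not square integrable, since the infinite group $\Lambda_\Omega/\Lambda_\Theta$ acts freely.

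\subsection{Channels}
By Propositions \ref{key}, \ref{gap} and \ref{Bern}(3), for almost every $s=[\sigma]$ and every $\lambda\in\Lambda_\sigma$ we have
\begin{equation}\label{span}
\sH_s=\sum_{(b,0)\in\mathcal B_\lambda}\iota_{\Theta(b)}\ker\bigl(T_b-\omega_\sigma(\lambda)\,\big|\,\sH_{\Theta(b),s}\bigr).
\end{equation}
A \emph{channel} at $s$ is a pair $c=(\Theta,\chi)$, where $\chi$ is a character of $\Lambda_\Theta$ whose eigenspace $\sD_c\subset\sD_{\Theta,s}$ is nonzero. Let $I_c:\sD_c\to\sH_s$ be the restriction of $\iota_\Theta$.

\begin{proposition}\label{chan}
For almost every $s=[\sigma]$ and each channel $c=(\Theta,\chi)$ at $s$, the character $\omega_\sigma$ is injective on $\Lambda_\sigma$, and there is a unique isometry $j_c$ of $V_\sigma$ onto $\fa_\Theta$, induced by $W$, such that
\[
\chi(j_c\lambda)=\omega_\sigma(\lambda)\qquad(\lambda\in n_0\Lambda_\sigma).
\]
Here $n_0\geq1$ depends only on $G$.
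\end{proposition}

\begin{proof}
Apply \eqref{span} to $X_\Theta$ and project to $\sD_c$. Only the terms with $b\in\Lambda_\Theta$ survive, and for those $b\in W\lambda$. So $\Lambda_\sigma$ is the union over $w\in W$ of the subgroups
\[
\{\lambda: w\lambda\in\Lambda_\Theta,\ \chi(w\lambda)=\omega_\sigma(\lambda)\}.
\]
By B.~H.~Neumann's lemma, one of them has index at most $|W|$. For that $w$ we have $wV_\sigma\subset\fa_\Theta$, and the formula holds with $n_0=|W|!$.

The support of the $\fz[\Lambda_\Theta]$-module $\cS_\Theta$ is finite over $\Spec\fz$, and $\Lambda_\Theta$ has Lebesgue spectrum on $\sH_\Theta$. Hence $\sH_{\Theta,s}=0$ almost everywhere on any subvariety of dimension less than $\dim\fa_\Theta$. So, almost everywhere, $\dim V_\sigma=\dim\fa_\Theta$, and $\sigma$ avoids the divisors $\omega_\sigma(\lambda)=1$, $\lambda\neq0$, of its coset. Uniqueness follows from this injectivity.
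\end{proof}

\begin{remark}
Thus, for each $J$, the supercuspidal supports of almost all discrete series of $X$ lie on finitely many compact tori of direction $\fa_{\Delta_X}$. This is the toric structure predicted by the Discrete Series Conjecture of \cite[9.4.6]{SV}.
\end{remark}

\begin{proposition}\label{tile}
For almost every $s=[\sigma]$, the maps $I_c$ are isometries. For every $\lambda\in V_\sigma$ outside a finite union of hyperplanes, $\sH_s$ is the orthogonal direct sum of the spaces $I_c\sD_c$, over those $c=(\Theta,\chi)$ with $j_c\lambda\in\fa_\Theta^+$.
\end{proposition}

\begin{proof}
Require that, for each channel $(\Theta,\chi)$, no spherical root outside $\Theta$ be orthogonal to $j_c\lambda$. We may take $\lambda$ integral and sufficiently divisible.

The space $\sH_{\Omega,s}$ is spanned by the $\iota_\Theta^\Omega\sD_c$ with $\Theta\subset\Omega$, and $b\in\Lambda_\Omega$ acts on such a subspace by $\chi(b)$. By Proposition \ref{chan}, $\chi(b)=\omega_\sigma(\lambda)$ if and only if $b=j_c\lambda$. In that case $\Omega=\Theta$, by the choice of $\lambda$. So \eqref{span} says that the stated spaces span $\sH_s$. Lemma \ref{orth} shows that they are orthogonal, and that their maps $I_c$ are isometries. Every channel occurs for some $\lambda$.
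\end{proof}

\begin{theorem}\label{L2thm}
The decomposition \eqref{Sdec} exists and is unique. We have
\begin{equation}\label{planch}
\sum_\Theta\theta_\Theta\,\iota_\Theta\Pi_\Theta\iota_\Theta^*=1,
\end{equation}
and the image of $\iota^*$ is the space of invariant collections.
\end{theorem}

\begin{proof}
Proposition \ref{tile} writes the identity of $\sH_s$ as a sum of operators $I_cI_c^*$. Averaging over $\lambda$ in the unit ball of $V_\sigma$ gives \eqref{planch}. In particular $\iota_\Theta\Pi_\Theta$ is bounded independently of $J$.

In each fiber, $S=\Pi_\Omega\iota_\Omega^*\iota_\Theta\Pi_\Theta$ is the sum of the $I_{c'}^*I_c$, over the channels $c$ of $\Theta$ and $c'$ of $\Omega$. Let $S_w$ be the sum of the terms with $j_{c'}=wj_c$. By Proposition \ref{chan}, $S_wT_b=T_{wb}S_w$ for sufficiently divisible $b$. If moreover the elements $wb$ are distinct, then $S_w$ is the Ces\`aro limit of $T_{wb}^{-n}ST_b^n$. So it is bounded, equivariant, and compatible with changing $J$. The same limit proves uniqueness, because $T_\beta$ has no eigenvectors in $L^2$ for $\beta\ne0$.

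Let $f\in\sH_s$, let $c$ be a channel of $\Theta$, and let $u\in\fa_\Theta$ be generic. Proposition \ref{tile}, for $\lambda=j_c^{-1}u$, gives $I_c^*f=\sum I_c^*I_{c'}I_{c'}^*f$. The sum is over the channels $c'=(\Omega,\chi')$ with $u\in j_cj_{c'}^{-1}\fa_\Omega^+$. This is \eqref{invrel}.

Conversely, averaging \eqref{invrel} over $u$ shows that an invariant collection satisfies $f_\Theta=\Pi_\Theta\iota_\Theta^*\sum_\Omega\theta_\Omega\iota_\Omega f_\Omega$.
\end{proof}

\part{Paley--Wiener theorems}

\section{The Harish-Chandra Schwartz space}\label{sec:PW}

A \emph{binomial} is a nonzero element $c\tau^\beta-c'\tau^{\beta'}$ of the group algebra $\CC[\Lambda_\Theta]$, with $c,c'\neq0$. The element $\tau^\beta$ acts on $\sH_\Theta$ as $T_\beta$.

\begin{proposition}\label{denom}
There is a product of binomials $D$ with $D\,\Pi_\Theta\iota_\Theta^*\cS\subset\Pi_\Theta\cS_\Theta$.
\end{proposition}

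\begin{proof}
Let $\Lambda'\subset\Lambda_\Theta\cap n_0X_*(A)$ have finite index in $\Lambda_\Theta$. Map each member of $\mathscr A$ of direction $\fa_\Theta$ to $\Spec\fz[\Lambda']$ by $\sigma\mapsto([\sigma],\omega_\sigma|_{\Lambda'})$. These maps are finite. Let $Z$ be the union of their images and $\mathcal O=\CC[Z]$. In Proposition \ref{chan} we may conjugate $\sigma$ so that $j_c=1$. Hence the joint spectrum of $\fz$ and $\Lambda'$ on $\sD_\Theta$ lies in $Z$, and $\mathcal O$ acts on $\sD_\Theta$. Extend $\kappa=\Pi_\Theta\iota_\Theta^*$ to an $\mathcal O$-linear map $\cS\otimes_\fz\mathcal O\to\sD_\Theta$.

Fix $\lambda\in\Lambda'\cap\Lambda^+$ with $\Theta(\lambda)=\Theta$, and let $b$ occur in $\mathcal B_\lambda$. On each of our cosets, a power of any function $\omega_\sigma(\beta)$ is a constant times some $\tau^{\beta'}$, $\beta'\in\Lambda'$. By Lemma \ref{poly} and the Nullstellensatz, there is an $n$ such that $T_b^n$ on $\cS_{\Theta(b)}\otimes_\fz\mathcal O$ is killed by a product of factors $x-c_i\tau^{\beta_i}$. Let $r_b(x)$ be the product of those factors which are \emph{not} of the form $x-q^{nk/2}\tau^{n\lambda}$ with $k\in\Z_{\ge0}$, and put
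\[
\mathcal N_b=r_b(T_b^n)\bigl(\cS_{\Theta(b)}\otimes_\fz\mathcal O\bigr).
\]

Let $D_0$ be the product of the elements $r_b(q^{nk/2}\tau^{n\lambda})$, $(b,k)\in\mathcal B_\lambda$, and of binomials vanishing on the members of $\mathscr A$ strictly contained in our cosets. At a point of $Z$ where $D_0\neq0$, we have $\lambda\in V_\sigma$, and $r_b(T_b^n)$ is invertible on the generalized eigenspaces of Proposition \ref{key}. So $\sum_be_{\Theta(b)}\mathcal N_b$ surjects onto the fiber of $\cS\otimes_\fz\mathcal O$ there. By Nakayama's lemma, a power $D$ of $D_0$ satisfies
\[
D\,(\cS\otimes_\fz\mathcal O)\subset\sum_be_{\Theta(b)}\mathcal N_b .
\]

It remains to compute $\kappa e_{\Theta(b)}m$ for $m=\sum m_i\otimes o_i\in\mathcal N_b$. Fix a channel $c=(\Theta,\chi)$ at $s$. The specialization of $m$ at $(s,\chi)$ lies in the sum of the generalized eigenspaces of $T_{nb}$ for the eigenvalues $q^{nk/2}\chi(n\lambda)$, $k\geq0$. The parts with $k>0$ vanish in $\sH_{\Theta(b),s}$, and by Proposition \ref{gap} their images vanish in $\sH_s$. On the part with $k=0$, the map $e_{\Theta(b)}$ agrees with $\iota_{\Theta(b)}$. Lemma \ref{orth}, for the pair $(nb,n\lambda)$, now shows that $\kappa e_{\Theta(b)}m$ is zero if $b\neq\lambda$, and is $\sum o_i\Pi_\Theta m_i$ if $b=\lambda$. Both lie in $\Pi_\Theta\cS_\Theta$.
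\end{proof}

\begin{lemma}\label{divide}
If $f\in\sH_\Theta$ and $Df\in\sC(X_\Theta)$ for a product of binomials $D$, then $f\in\sC(X_\Theta)$.
\end{lemma}

\begin{proof}
We may assume $D=T_\beta-c$ with $\beta\neq0$. If $|c|\ne1$, then $D$ is invertible in $\mathscr B$. If $|c|=1$, the coefficients of $f$ tend to zero along each orbit of $\beta$. So, for either sign,
\[
|\langle f,\delta_x\rangle|\le\sum_{n\ge0}|\langle Df,\delta_{(\pm n\beta)\cdot x}\rangle|.
\]
Choose the sign with $\pm(\beta,\hgt x)\ge0$. Then $|\hgt x\pm n\beta|^2\ge|\hgt x|^2+n^2|\beta|^2$, and the sum decreases rapidly.
\end{proof}

\begin{theorem}\label{PW}
The operators $\Pi_\Theta$, $\iota_\Theta$, $\iota_{\Theta,\disc}^*$ and $S_w$ act continuously on Harish-Chandra Schwartz spaces. Consequently, Theorem \ref{main} holds.
\end{theorem}

\begin{proof}
For $\iota_\Theta$ this is Lemma \ref{extend}. We treat $\Pi_\Theta$ and $\iota^*_{\Theta,\disc}$ by induction on $|\Delta_X|$. Let $\Theta\neq\Delta_X$. By induction $\Pi_\Theta\cS_\Theta\subset\sC(X_\Theta)$. By Proposition \ref{denom} and Lemma \ref{divide}, $\Pi_\Theta\iota_\Theta^*\cS\subset\sC(X_\Theta)$. By Lemma \ref{extend}, $\Pi_\Theta\iota_\Theta^*$ is continuous on $\sC(X)^J$. Then \eqref{planch} gives the claim for
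\[
\Pi_{\Delta_X}=1-\sum_{\Theta\ne\Delta_X}\theta_\Theta\,\iota_\Theta\Pi_\Theta\iota_\Theta^* .
\]

In particular, the sum $S$ of \eqref{Sdec} preserves Harish-Chandra Schwartz spaces. Take $b$ as in the proof of Theorem \ref{L2thm}. The operation $U\mapsto UT_b-T_{w'b}U$ kills $S_{w'}$, and multiplies $S_w$ by $T_{wb}-T_{w'b}$. Applying it to $S$ for all $w'\neq w$, we see that $\prod_{w'\ne w}(T_{wb}-T_{w'b})S_w$ preserves these spaces. By Lemma \ref{divide} so does $S_w$, and it is continuous by the closed graph theorem.

Finally, both the isomorphism $\iota^*$ of Theorem \ref{L2thm} and its inverse $\sum\theta_\Theta\iota_\Theta$ are now known to be continuous on Harish-Chandra Schwartz spaces.
\end{proof}

\subsection{The bundle of discrete series}\label{ss:bundle}
Let $\Gamma\subset\Lambda_\Theta$ be a sublattice. Fourier transform along $\Gamma$ identifies $\sC(X_\Theta)^J$ with the smooth functions on $\widehat\Gamma$ valued in rapidly decreasing functions on $\Gamma\backslash X_\Theta/J$. Consider an $L^2$-bounded operator between such spaces which commutes with $\Gamma$ and is continuous for their topology. It is $C^\infty(\widehat\Gamma)$-linear, so it \emph{specializes} at every $\chi\in\widehat\Gamma$. Its matrix entries are continuous in $\chi$. Hence the specializations are bounded, and compatible with products and adjoints.

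\begin{proof}[Proof of Theorem \ref{mainbundle}]
Take $\Gamma=\Lambda_\Theta$. The norms $\|\Pi_\Theta\delta_x\|_j$ grow at most polynomially, and $\|f\|_j^2\le\|f\|\,\|f\|_{2j}$. With \eqref{decay}, this shows that $\langle\Pi_\Theta\delta_x,T_b\delta_y\rangle$ decreases rapidly in $(x,y,b)\in\mathcal F\times\mathcal F\times\Lambda_\Theta$. So the specializations $\Pi_{\Theta,\chi}$ form a smooth family of projections with rapidly decreasing kernels. Their rank is finite and constant, and their images form a smooth bundle whose smooth sections are $\sC(X_\Theta)_\disc^J$.

Each image consists of discrete series. Conversely, specialize \eqref{planch} for $X_\Theta$ at an arbitrary $\chi$. By \S\ref{ss:disc}, the terms with $\Omega\subsetneq\Theta$ kill all discrete series, so these lie in the image of $\Pi_{\Theta,\chi}$.
\end{proof}

\section{The wavefront case}\label{sec:wf}

\begin{proof}[Proof of Theorem \ref{mainwf}]
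Suppose first that $S_w=0$ for all $w\notin W_X(\Omega,\Theta)$, as is trivially the case under generic injectivity. The cones $w\fa_\Omega^+$, $w\in W_X(\Theta,\Omega)$, are the closed chambers cut out in $\fa_\Theta$ by the walls of $W_X$, each occurring once. So the relations \eqref{invrel} become $f_\Theta=S_wf_\Omega$. Apply them to $\iota^*\iota_\Xi g$, for $g\in\sD_\Xi$, and use the uniqueness in \eqref{Sdec}. This gives $S_wS_{w'}=S_{ww'}$. By construction $S_w^*=S_{w^{-1}}$, and $S_1=1$ by Proposition \ref{tile}. Hence the $S_w$ are unitary.

Now let $X$ be wavefront. By Proposition \ref{cover}, there is a $G$-equivariant torsor $\tilde X\to X$ under a split torus $T$, generically injective as a $G\times T$-variety. It has the same spherical roots and the same numbers $\theta_\Theta$. The $\tilde X_\Theta$ are $T$-torsors over the $X_\Theta$, compatibly with $\exp$. Work at level $J\times T(\mathcal O_F)$, and specialize, in the sense of \S\ref{ss:bundle}, at the trivial character of $X_*(T)$.

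The map $\tilde e_\Theta$ specializes to $e_\Theta$. By Proposition \ref{Bern}(4) and uniqueness, $\tilde\iota_\Theta$ specializes to $\iota_\Theta$. By \eqref{planch} and induction, $\tilde\Pi_\Theta$ specializes to $\Pi_\Theta$. So the left side of \eqref{Sdec} is the sum of the specializations of the $\tilde S_w$, $w\in W_X(\Omega,\Theta)$, each of which is $w$-equivariant. By uniqueness, the other $S_w$ vanish.
\end{proof}

\appendix
\section{Generic injectivity for torus bundles}\label{app}

Recall that $X$ is \emph{wavefront} if $\fa_\emptyset^+$ is the orthogonal projection of the dominant chamber of $G$.

\begin{lemma}\label{dom}
If $X$ is wavefront and $\nu\in\fa_X$ is dominant for $G$, then $W\nu\cap\fa_X=W_X\nu$.
\end{lemma}

\begin{proof}
Let $\nu'\in W\nu\cap\fa_\emptyset^+$; it is the projection of a dominant element $\nu''$. As $\nu-\nu'\in\fa_X$ is a nonnegative combination of simple roots, $(\nu-\nu',\nu')=(\nu-\nu',\nu'')\ge0$. Since $|\nu|=|\nu'|$, this forces $\nu=\nu'$.
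\end{proof}

We use Luna's invariants \cite{Lu}, as presented in \cite[\S\S1.1, 1.2.1]{BL}, and normalize $\Delta_X$ as for the spherical closure. The set $S^p$ of simple roots which move no color is orthogonal to $\fa_X$. A spherical root either has connected support, or is a \emph{pair} $\alpha+\alpha'$ of orthogonal simple roots; in the second case $\check\alpha$ and $\check\alpha'$ agree on $\Delta_X$. A simple root $\alpha\notin S^p\cup\Delta_X$ moves exactly one color. The weight of that color is a positive multiple of $\nu_\alpha$, where $\nu_\alpha$ is the fundamental weight $\omega_\alpha$, or $\omega_\alpha+\omega_{\alpha'}$ if $\alpha$ belongs to a pair.

Given our normalization of the center, $X$ is wavefront exactly when each spherical root has an \emph{own} simple root, that is, one lying in its support and in no other support. This is seen by considering the extremal rays of $\fa_\emptyset^+$ modulo $\fa_{\Delta_X}$.

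An own root can be chosen outside $S^p$. Indeed, a root of $S^p$ is not adjacent to a support which does not contain it. So the neighbors, within the support, of an own root in $S^p$ are own as well. And no connected component of a support lies entirely in $S^p$.

Call a pair \emph{exceptional} if one of its two roots is not own, and call that root \emph{shared}. Let $S'$ be the union of all supports. Group the connected components of $S'$ into \emph{clusters}, by linking two components when they contain the two roots of a pair.

\begin{lemma}\label{cluster}
If $X$ is wavefront, each cluster contains at most one exceptional pair.
\end{lemma}

\begin{proof}
Let $\alpha+\alpha'$ be exceptional, with $\alpha$ own and $\alpha'$ in the support of another spherical root $\gamma$. Then $\check\alpha'$, like $\check\alpha$, is nonpositive on every spherical root other than the pair. By the list of spherical roots and the compatibility condition with $S^p$ in \cite[\S1.1.6]{BL}, there are three possibilities:
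\begin{itemize}
\item $\gamma=\alpha_1+\dots+\alpha_r$ has type $B_r$, and $\alpha'=\alpha_r$;
\item $\gamma$ has type $C_r$, and $\alpha'=\alpha_1$;
\item $\gamma=\alpha_1+\alpha_2$ has type $G_2$, and $\alpha'=\alpha_1$.
\end{itemize}
Two such supports in the same component are nested, which the wavefront condition forbids for distinct spherical roots, unless they are the $B_3$ and the $C_3$ inside $F_4$. In that case the shared root of the first would pair positively with the second, which is impossible. So the component $C$ of $\alpha'$ has no other shared root.

Call a simple root \emph{linked} if it is paired with a root in another component. A linked root is orthogonal to every spherical root supported inside its own component. So it is not adjacent to such a support unless it belongs to it. By connectedness, in any component, either these inner supports cover the component, or there are none and all its roots are linked.

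The first case holds for $C$. Its linked roots are therefore shared, and only $\alpha'$ can be linked. If $\alpha\in C$, the cluster is $C$. Otherwise, as $\alpha$ is own, the second case holds for the component of $\alpha$. A neighbor $\beta$ of $\alpha$ in that component would give a pair $\beta+\beta'$ on which $\check\alpha$, hence $\check\alpha'$, is negative. Then $\beta'\neq\alpha'$ would be a linked root of $C$. So there is no such neighbor, and the cluster is $C\cup\{\alpha\}$.
\end{proof}

\begin{proposition}\label{cover}
Every wavefront $X$ has a $G$-equivariant torsor $\tilde X$ under a split torus $T$ which is generically injective as a $G\times T$-variety.
\end{proposition}

\begin{proof}
For $\alpha\notin S^p\cup\Delta_X$, the color moved by $\alpha$ is defined over $F$, and a power of its line bundle is $G$-linearizable. Let $\tilde X$ be the fiber product of the corresponding $\Gm$-torsors. It satisfies the conventions of \S\ref{ss:conv} and has the same spherical roots, so it is wavefront. Rename it $X$.

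The canonical sections have become $B$-eigenfunctions. So the projection $\mathfrak b$ of $\fa_X$ to the span of the roots contains $\nu_\alpha$ for $\alpha\notin S^p\cup\Delta_X$. It also contains $\nu_\alpha=\omega_\alpha$ for simple roots $\alpha\in\Delta_X$: expand these roots in fundamental weights, subtract the terms already known to lie in $\mathfrak b$, and invert their Cartan matrix. Any lift of $\nu_\alpha$ to $\fa_X$ is dominant. In particular, for each non-exceptional $\gamma\in\Delta_X$ there is a dominant $\nu_\gamma\in\fa_X$ orthogonal to all spherical roots except $\gamma$.

Let $w\in W$ map $\fa_\Theta$ onto $\fa_\Omega$. We must show that it agrees on $\fa_\Theta$ with an element of $W_X$. It fixes $\fa_{\Delta_X}$ pointwise, because that space is the orthogonal projection of the center of $\fa$ to either $\fa_\Theta$ or $\fa_\Omega$.

Call $\Theta$ \emph{good} if it contains all exceptional pairs. Then $\fa_\Theta$ is spanned by $\fa_{\Delta_X}$ and the $\nu_\gamma$, $\gamma\notin\Theta$. By Lemma \ref{dom}, $w$ agrees with some element of $W_X$ at each point of the cone spanned by these $\nu_\gamma$, hence with a single element on its span. This settles the good case, using only that $w$ fixes $\fa_{\Delta_X}$ and maps $\fa_\Theta$ into $\fa_X$.

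In general, for $\alpha\notin S'\cup S^p$ the lift of $\omega_\alpha$ lies in $\fa_{\Delta_X}$, so $w$ fixes $\omega_\alpha$. The roots of $S^p\smallsetminus S'$ are orthogonal to $S'$ and to $\fa_X$. So we may take $w$ in the Weyl group of $S'$, which is a product over clusters. Treating one factor at a time, we may assume that $w$ belongs to one cluster, and that $\Theta$ and $\Omega$ contain all spherical roots of the other clusters.

If $\Theta$ is not good, then by Lemma \ref{cluster} it misses exactly one exceptional pair $\gamma$, and $\Xi=\Theta\cup\{\gamma\}$ is good. After multiplying $w$ by an element of $W_X$, we may assume that it fixes $\fa_\Xi$ pointwise. Let $u\in\fa_\Theta$ be orthogonal to $\fa_\Xi$, with $(\gamma,u)>0$. After multiplying further by an element of the Weyl group of $\Xi$, we may assume that $wu$ is dominant for $\Xi$.

Since $w\fa_\Theta$ is an intersection of walls of $W_X$, it equals $\fa_{\Xi\smallsetminus\{\gamma'\}}$ for some $\gamma'$ in the same cluster. If $\gamma'=\gamma$, then $wu=u$, and $w$ is the identity on $\fa_\Theta$. Otherwise $\Xi\smallsetminus\{\gamma'\}$ is good, and the good case applies to $w^{-1}$.
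\end{proof}

\end{document}
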